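\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem*{theorem-nonumber}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Spec}{Spec}
\newcommand{\sO}{\mathcal O}
\newcommand{\sC}{\mathcal C}
\newcommand{\sG}{\mathcal G}
\newcommand{\PP}{\mathbf P}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{An Oka Principle for Orthogonal and Symplectic Bundles\\ on Projective Space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

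\begin{abstract}
We prove that the holomorphic structures on a smooth orthogonal bundle of rank at least $2n+3$, or on a smooth symplectic
bundle of rank at least $2n+2$, over complex projective $n$-space form a non-empty, weakly contractible space. There is no
condition on the characteristic classes. The Atiyah--Bott description of the homotopy type of the moduli of bundles on a curve
therefore holds for these groups on $\PP^n$.
\end{abstract}

\section*{Introduction}

Let $G$ be a complex reductive group and $\xi$ a smooth $G$-bundle on a complex manifold $X$. We write $\sC(\xi)$ for the space
of holomorphic structures on $\xi$, that is, of integrable $\bar\partial$-operators, with the $C^\infty$ topology. When $X$ is a
compact curve, integrability is automatic and $\sC(\xi)$ is an affine space. Its homotopy quotient by the gauge group is then a
component of $\Map(X,BG)$, and this is the starting point of the work of Atiyah and Bott \cite{AB}. In higher dimension
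$\sC(\xi)$ is cut out by the non-linear equation $\bar\partial^2=0$. On a Stein manifold, Grauert's Oka principle \cite{Gra}
says that the holomorphic and topological classifications still agree. On projective space, even the non-emptiness of
$\sC(\xi)$ is an old problem (see \cite{Sn}). For rank two bundles it was proved by Schwarzenberger \cite{Sw} on $\PP^2$, and by
Atiyah and Rees \cite{AR}, using a construction of Horrocks, on $\PP^3$. The connectedness of $\sC(\xi)$ would imply that the
topological type is the only deformation invariant of a bundle. Its contractibility would be the full Oka principle.

Beyond curves, comparisons between holomorphic and topological moduli have mostly been asymptotic. The Atiyah--Jones conjecture
concerns bundles on a surface whose second Chern class tends to infinity (\cite{BHMM}, \cite{Ki}). The theorems of Segal
\cite{Se}, Mostovoy \cite{Mo} and Aumonier \cite{Au} concern maps or sections whose degree tends to infinity. One can instead
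let the rank tend to infinity, as in \cite{BS} and \cite{BV}, or pass to semi-topological $K$-theory and perfect complexes
(\cite{FW}, \cite{Gro}). For bundles with a bilinear form, Arason \cite{Ar} and Walter \cite{Wa} computed the Witt groups of
projective space, and Zibrowius \cite{Zi} identified the Grothendieck--Witt groups of cellular varieties with $KO$-groups. These
results describe a bundle only after other bundles, of uncontrolled rank, have been added to it. Here we fix both the rank and
the topological type.

An \emph{orthogonal} or \emph{symplectic} bundle is a complex vector bundle with a non-degenerate symmetric or skew-symmetric
bilinear form, with values in the trivial line bundle. A holomorphic structure on it is required to make the form holomorphic.
Theorems \ref{uniqueness} and \ref{existence} together give the following.

\begin{theorem-nonumber}
Let $\xi$ be a smooth orthogonal bundle of rank $N\ge 2n+3$, or a smooth symplectic bundle of rank $N\ge 2n+2$, on $\PP^n$. Then
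$\sC(\xi)$ is non-empty and weakly contractible.
\end{theorem-nonumber}

In the orthogonal case the bound is within two of the usual topological stable range $N\ge 2n+1$. We make no claim about smaller
ranks.

For the proof, we write a family of holomorphic structures as the homology of a self-dual monad
$A\to F\oplus F^\vee\to A^\vee$, in the manner of Horrocks \cite{Ho} and Barth--Hulek \cite{BH}, with $F$ a sum of very negative
line bundles. Isotropic subbundles of the homology are defined by quadratic equations. However, they can be produced from
bilinear forms on $F$, subject only to an \emph{open} condition, and Aumonier's theorem applies to these forms. The topological
obstruction to the open condition lies in a $KO$-group, and we remove it by changing the monad. The resulting isotropic
subbundles are negative enough to be contracted by a second application of the same theorem. The last section contains examples.

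\section{Sections of a family}

Throughout, $X=\PP^n$ with $n\ge1$, and $S$ is a compact polyhedron. We write $C(Y)$ for the ring of continuous complex
functions on a space $Y$, and $X_S$ for the scheme $\PP^n_{C(S)}$. Regularity is meant in the sense of Castelnuovo--Mumford.

\begin{definition}
A \emph{smooth family} is a vector bundle $E$ on $S\times X$ whose transition functions are smooth along $X$, with all these
derivatives continuous on $S\times X$. A \emph{holomorphic family} is a smooth family with integrable $\bar\partial$-operators on
the slices $E_s$ that vary continuously in the $C^\infty$ topology. A family, or a cohomology class, is \emph{constant} if it is
pulled back from $X$.
\end{definition}

By partitions of unity, continuous bundles, subbundles, isomorphisms and homotopies on $S\times X$ can be replaced by smooth ones
in this sense. No change is needed over a subpolyhedron of $S$ where they are already smooth. We use this without further
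comment. For a smooth bundle $\beta$ on $X$, a continuous map $S\to\sC(\beta)$ is the same as a holomorphic family together with
a smooth isomorphism to the constant family $\beta$.

\begin{lemma}\label{algebraic}
\begin{enumerate}
\item The slices of a holomorphic family $E$ are all $\rho$-regular for some $\rho$. If they have no higher cohomology, the
spaces $H^0(E_s)$ form a vector bundle on $S$.
\item The exact category of holomorphic families is equivalent to that of algebraic vector bundles on $X_S$.
\end{enumerate}
\end{lemma}

\begin{proof}
Locally on $S$, the Dolbeault Laplacians form a continuous family of Fredholm operators. The dimensions of their kernels are
upper semicontinuous, and the kernels vary continuously where these dimensions are constant. This gives (1), since $S$ is compact
and Euler characteristics are locally constant.

An algebraic bundle on $X_S$ clearly defines a holomorphic family. Conversely, by (1) a holomorphic family $E$ is a quotient of
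some $\sO(-t)^a$. Applying this to the kernel as well, we write $E$ as the cokernel of a matrix of forms with coefficients in
$C(S)$. We may assume that this matrix has the same rank $q$ at all points of $S\times X$, which are the closed points of $X_S$.
Its minors of size $q+1$ are zero, and its minors of size $q$ generate the unit ideal sheaf. So its cokernel on $X_S$ is locally
free.

Every algebraic bundle on $X_S$ is the kernel of a map $\sO(t)^a\to\sO(t')^{a'}$ of locally constant rank. A section of the
corresponding family that is holomorphic on slices is therefore a tuple of forms with continuous coefficients, and is algebraic.
Applied to bundles of homomorphisms, this shows that the morphisms agree. On both sides exactness is tested at closed points.
\end{proof}

Two holomorphic families are \emph{concordant} if they are the ends of a holomorphic family over $S\times[0,1]$. An extension of
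$E''$ by $E'$ is concordant to $E'\oplus E''$ through such extensions: split it smoothly, and scale the off-diagonal term of
$\bar\partial$.

\begin{lemma}\label{stable}
If the class of a holomorphic family $E$ in $KU^0(S\times X)$ is constant, there are constant sums of line bundles $C,D$ such
that $E\oplus C$ is concordant to $D$.
\end{lemma}

\begin{proof}
By the algebraic and topological projective bundle theorems, $K_0(X_S)$ and $KU^0(S\times X)$ are both free over $KU^0(S)$ on
$\sO,\dots,\sO(n)$. Hence $[E]=[C_1]-[C_2]$ in $K_0(X_S)$, with $C_1,C_2$ constant sums of line bundles. The same relation holds
in the group completion of the monoid of concordance classes. So $E\oplus C_2\oplus E'$ is concordant to $C_1\oplus E'$ for some
family $E'$. Choose a surjection $\sO(-t)^a\to E'$ and add its kernel to both sides.
\end{proof}

We need two results from the literature.

\begin{itemize}
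\item[(A)] (Aumonier \cite[Theorem 1.1 and \S2]{Au}, for jets of order zero.) Let $E$ be an $l$-jet ample bundle on $X$, and let
$\Sigma$ be a closed algebraic subset of its total space, of codimension at least $n+1$. The inclusion of the holomorphic sections
avoiding $\Sigma$ into the continuous sections avoiding $\Sigma$ is an isomorphism on integral homology in degrees less than $l$.
\item[(M)] (Galatius and Randal-Williams \cite[Proposition 2.6 and its proof]{GRW}, extending a lemma of Weiss.) A Serre
microfibration with $q$-connected fibres is $(q+1)$-connected, and has the homotopy lifting property for complexes of dimension at
most $q$. An open subset of a fibre bundle is a Serre microfibration over the base.
\end{itemize}

In particular, if the base in (M) is a polyhedron of dimension at most $q$, then every section over a subpolyhedron extends.

\begin{proposition}\label{hprinciple}
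Let $S'\subset S$ be a subpolyhedron. Let $E$ be a holomorphic family such that every $E_s(-l)$ is $0$-regular, where
$l\ge\dim S+2$. Let $\Sigma\subset E$ be a closed subset which is algebraic in each slice and has codimension at least $n+2$ in
each fibre $E_{(s,x)}$. Let $\sigma$ be a continuous section avoiding $\Sigma$, holomorphic on the slices over $S'$. Then
$\sigma$ is homotopic, relative to $S'\times X$ and through sections avoiding $\Sigma$, to a section holomorphic on all slices.
\end{proposition}

\begin{proof}
Let $\Gamma_s^{h}\subset\Gamma_s$ be the spaces of holomorphic and of continuous sections of $E_s$ avoiding $\Sigma$. The bundle
$E_s$ is a quotient of a sum of copies of $\sO(l)$, so it is $l$-jet ample and globally generated. Thus $\Gamma_s^h$ is the
complement in $H^0(E_s)$ of an algebraic set of codimension at least two, and is simply connected. The space $\Gamma_s$ is simply
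connected by transversality, since $\Sigma_s$ is a finite union of submanifolds of real codimension at least $2n+4$. By (A) and
Whitehead's theorem, the homotopy fibres of $\Gamma_s^h\to\Gamma_s$ are $(l-2)$-connected.

Consider the pairs $(s,\gamma)$, where $\gamma$ is a path of continuous sections of $E_s$ from $\sigma_s$ to a holomorphic
section. By Lemma \ref{algebraic}, they form a bundle of affine Banach spaces over $S$. The pairs for which $\gamma$ avoids
$\Sigma$ form an open subset, whose fibres are the homotopy fibres above. Constant paths give a section over $S'$, and by (M) it
extends to $S$.
\end{proof}

\section{The presentation of a family}

Let $\eps=\pm1$. An \emph{$\eps$-bundle} is an orthogonal bundle if $\eps=1$ and a symplectic bundle if $\eps=-1$. A
\emph{Lagrangian} is a subbundle $L$ with $L=L^\perp$. The hyperbolic bundle $H(P)$ is $P\oplus P^\vee$ with the form
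$$b\big((x,y),(x',y')\big)=y(x')+\eps\, y'(x).$$
A \emph{formation} $(E;L_0,L_1)$ is an $\eps$-bundle with two Lagrangians.

Let $Y$ be a compact polyhedron. The continuous formations on $Y$, modulo homotopy and modulo formations with $L_0=L_1$, form a
group $G^\eps(Y)$ under direct sum. In it,
$$[E;L_0,L_1]+[E;L_1,L_2]=[E;L_0,L_2].$$
One has $G^+(Y)=[Y,O/U]$ and $G^-(Y)=[Y,Sp/U]$. There are homomorphisms $h:KU^0(Y)\to G^\eps(Y)$ and $f:G^\eps(Y)\to KU^0(Y)$,
given by
$$h(P)=[H(P);P^\vee,P],\qquad f[E;L_0,L_1]=[L_0]-[L_1].$$
The inclusion of the Lagrangian Grassmannian of $\CC^{2m}$ into that of $\CC^{2m+2t}$ is $(2m-1)$-connected, for either sign.
Obstruction theory therefore gives the following.

\begin{itemize}
\item[(L)] Let $E$ be an $\eps$-bundle of rank $2m$ on $Y$, with $2m-1>\dim Y$. If $E$ is stably hyperbolic, it has a Lagrangian.
For any Lagrangian $L_0$, the map $L\mapsto[E;L_0,L]$ is a bijection from the homotopy classes of Lagrangians of $E$ to
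$G^\eps(Y)$.
\end{itemize}

We also use three known facts about the Grothendieck--Witt groups $GW^i$ and the Witt groups $W^i$, $i\in\ZZ/4$, of schemes over
$\CC$. Recall that $W^i$ is the quotient of $GW^i$ by the image of the hyperbolic map.

\begin{itemize}
\item[(W1)] (Balmer \cite{Ba}.) $W^0$ and $W^2$ are the usual Witt groups of orthogonal and symplectic bundles. Thus $V$ has class
zero exactly when $V\oplus E_1\cong E_2$ for some $\eps$-bundles $E_1,E_2$ having Lagrangians.
\item[(W2)] (Walter \cite{Wa}; see also \cite{Ro}.) For a commutative $\CC$-algebra $R$, the $W^*(R)$-module $W^*(\PP^n_R)$ is
free. A basis is $1$ if $n$ is even, and $1,\theta$ if $n$ is odd, where $\theta$ is the non-zero element of
$W^n(\PP^n_\CC)=\ZZ/2$. (The general case follows from the noetherian one by a direct limit.)
\item[(W3)] (Bott periodicity in Karoubi's hermitian form \cite{Ka}; see \cite{Sc}, \cite{KSW}.) For $i=0,1,2,3$, the groups
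$GW^i(C(Y))$ are respectively the Grothendieck group of orthogonal bundles, $G^-(Y)$, the Grothendieck group of symplectic
bundles, and $G^+(Y)$. The product of a bundle and a formation is their tensor product. There is a natural ring isomorphism
$GW^*(C(Y))\cong KO^{2*}(Y)$, and it carries the image of the hyperbolic map onto the image of realification $r$.
\end{itemize}

We write $W^i_{t}(Y)=W^i(C(Y))=KO^{2i}(Y)/\operatorname{im}r$.

Suppose $n=2p-1$ is odd. The exterior product makes $\Lambda^p\CC^{2p}\otimes\sO$ a $(-1)^p$-bundle on $X$. It has a holomorphic
Lagrangian $L_1$ whose fibre at $[x]$ is $x\wedge\Lambda^{p-1}\CC^{2p}$. For a fixed vector $v\ne0$ it also has the trivial
Lagrangian $L_0=(v\wedge\Lambda^{p-1}\CC^{2p})\otimes\sO$. We denote the formation $(\Lambda^p\CC^{2p}\otimes\sO;L_0,L_1)$ by
$\kappa$. Its class has degree $n$ modulo $4$.

\begin{proposition}\label{witt}
The $W^*_t(S)$-module $W^*_t(S\times X)$ is free, with basis $1$ if $n$ is even and $1,\kappa$ if $n$ is odd. The natural map
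$W^*(X_S)\to W^*_t(S\times X)$ is an isomorphism.
\end{proposition}

\begin{proof}
In the Bott exact sequence, the image of $r$ is the kernel of multiplication by $\eta\in KO^{-1}(\mathrm{pt})$. For even $j$, the
space $\PP^j/\PP^{j-2}$ is stably a suspension of the cone of $\eta$. The smash product of $KO$ with this cone is $KU$, so $\eta$
acts as zero on $KO^*(S\times\PP^j,S\times\PP^{j-2})$. Hence $r$ maps onto this group. Restriction from $S\times X$ to
$S\times\PP^j$ is surjective in complex $K$-theory. Thus a $KO$-class on $S\times X$ that vanishes on $S\times\PP^{j-2}$ is
congruent, modulo $\operatorname{im}r$, to one that vanishes on $S\times\PP^j$.

By induction, $W_t^*(S\times X)$ is generated by $1$ when $n$ is even. When $n$ is odd, it is generated by $1$ and the class
$\tau\in KO^{2n}(X)$ of the top cell. Restriction to a point of $X$ shows that the coefficient of $1$ in any relation is zero.
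For odd $n$ the manifold $X$ is spin, and integration over $X$ is a $KO^*(S)$-linear map sending $\tau$ to $\pm1$. So
$\eta u\tau=0$ implies $\eta u=0$ for $u\in KO^*(S)$. The generators therefore form a basis.

For odd $n$ this gives $W^n_t(X)=\ZZ/2\cdot\tau$, and we claim that $\kappa=\tau$ in this group. By Serre duality,
$$\chi\big(f(h(P))(-p)\big)=\chi(P^\vee(-p))-\chi(P(-p))=-2\chi(P(-p))$$
is even. On the other hand $\chi(L_0(-p))=0$, while the Koszul resolution
$$0\to\sO(-p)\to\CC^{2p}\otimes\sO(1-p)\to\dots\to\Lambda^{p-1}\CC^{2p}\otimes\sO(-1)\to L_1\to0$$
gives $\chi(L_1(-p))=\pm1$. So $\kappa$ is not in the image of $h$, which proves the claim.

Since $\kappa$ is algebraic, its class in $W^n(\PP^n_\CC)$ is non-zero, and equals $\theta$. The map in the statement is induced
by the morphism $\Spec C(S\times X)\to X_S$. It is $W^*(C(S))$-linear, and by (W2) it sends a basis to a basis.
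\end{proof}

From now on, $\xi$ is a smooth $\eps$-bundle on $X$ whose rank $N$ satisfies the bound of the main theorem. Write $N=2m-e$ with
$e\in\{0,1\}$, and put $\xi^+=\xi\oplus\sO^e$, where $\sO$ has the standard symmetric form. The bound says that
\begin{equation}\label{bound}
m\ge n+2\ \text{ if }\eps=1,\qquad m\ge n+1\ \text{ if }\eps=-1.
\end{equation}
In both cases $m-e\ge n+1$. By Proposition \ref{witt}, $W^2_t(X)=0$, and $W^0_t(X)=\ZZ/2$ is detected by the rank. So $\xi^+$ is
stably hyperbolic, and by (L) it has a smooth Lagrangian.

Fix $k\ge0$ and a continuous map from the sphere $S=S^k$ to $\sC(\xi)$. Let $V$ be the corresponding holomorphic family, and put
$V^+=V\oplus\sO^e$.

\begin{definition}
A \emph{presentation} $(P,A)$ of $V^+$ consists of a holomorphic family $P$, a holomorphic family of isotropic subbundles
$A\subset H(P)$, and a holomorphic isometry $A^\perp/A\cong V^+$. For a smooth Lagrangian $\mu$ of $\xi^+$, let
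$\tilde\mu\subset A^\perp$ be its inverse image, and set
$$c(P,A,\mu)=[H(P);P^\vee,\tilde\mu]\in G^\eps(S\times X).$$
\end{definition}

Topologically $H(P)\cong\xi^+\oplus H(A)$, and therefore
\begin{equation}\label{change}
c(P,A,\mu')-c(P,A,\mu)=[\xi^+;\mu,\mu'].
\end{equation}
So the class $c(P,A)$ of $c(P,A,\mu)$ modulo constant classes does not depend on $\mu$. There are two ways to change a
presentation.

\begin{enumerate}
\item[(i)] Given a holomorphic formation $(H(Q);Q^\vee,L)$, replace $(P,A)$ by $(P\oplus Q,A\oplus L)$. This adds the class of the
formation to $c$.
\item[(ii)] Given a holomorphic surjection $F\to P$ with kernel $Z$, we have $H(P)=Z^\perp/Z$ inside $H(F)$. Replace $(P,A)$ by
$(F,A_F)$, where $A_F\subset Z^\perp$ is the inverse image of $A$. There is an exact sequence $0\to Z\to A_F\to A\to0$. A smooth
splitting $F=P\oplus Z$ identifies $A_F$ with $A\oplus Z\subset H(P)\oplus H(Z)$. So this adds $h(Z)$ to $c$.
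\end{enumerate}

Put $J=\bigoplus_{j=0}^n\sO(j)^{k+1}$.

\begin{proposition}\label{presentation}
The family $V^+$ has a presentation $(P,A)$ such that
\begin{enumerate}
\item $P$ is a constant sum of line bundles;
\item $c(P,A)=0$;
\item $A^\vee$ is concordant to a constant bundle having $J$ as a direct summand.
\end{enumerate}
\end{proposition}

\begin{proof}
The class of $V^+$ in $W^*_t(S\times X)$ is that of $\xi^+$, which is zero. By Proposition \ref{witt} and (W1), there is a
holomorphic isometry $V^+\oplus E_1\cong E_2$, where $E_1,E_2$ have holomorphic Lagrangians $L_1,L_2$. Let $-E_2$ be $E_2$ with
the opposite form. Then
$$V^+\oplus E_1\oplus(-E_2)\cong E_2\oplus(-E_2)\cong H(E_2),$$
and $A=L_1\oplus L_2$ gives a presentation. We obtain (1) by operation (ii).

By Proposition \ref{witt} and (W3), every element of $G^\eps(S\times X)$ is congruent modulo constant classes to a sum of classes
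of the following kinds:
\begin{itemize}
\item a formation pulled back from $S$;
\item $h(U\otimes\sO(j))$, with $U$ a vector bundle on $S$;
\item for odd $n$, the formation $U\otimes\kappa$, with $U$ an orthogonal or symplectic bundle on $S$.
\end{itemize}
No negative terms are needed in the second kind, because we may add trivial bundles to $U$. Each of these is a holomorphic
formation $(H(Q_1);Q_1^\vee,L)$, where $Q_1=U_1\otimes\sO(j)$ for a bundle $U_1$ on $S$. Choose $U_2$ with $U_1\oplus U_2$ trivial
and put $Q_2=U_2\otimes\sO(j)$. Adding $(H(Q_2);Q_2^\vee,Q_2^\vee)$ leaves the class unchanged and replaces $Q_1$ by a constant sum
of line bundles. Applying (i) to such a representative of $-c(P,A)$, we obtain (1) and (2).

Now $f(c(P,A,\mu))=[P^\vee]-[A]-[\mu]$ is constant, so $[A^\vee]$ is constant. Choose $C$ for $A^\vee$ as in Lemma \ref{stable}.
Apply (i) with $Q=(C\oplus J)^\vee$ and $L=Q$. This gives (3), and changes $c$ only by a constant class.
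\end{proof}

\section{Lagrangians of a family}

By a \emph{form} on a bundle $F$ we now mean a map $\omega:F\to F^\vee$ with $\omega^\vee=-\eps\omega$. Its graph
$\Gamma_\omega$ is a Lagrangian of $H(F)$. The first two lemmas of this section are topological, and concern continuous bundles
on a compact polyhedron $Y$.

Write a form on $F\oplus T$ as a block matrix $(\omega_{ij})$. We say that it \emph{generates} the Lagrangian $L\subset H(F)$ if,
in every fibre, the map
$$\{(x,t):\omega_{21}x+\omega_{22}t=0\}\longrightarrow H(F),\qquad (x,t)\mapsto(x,\ \omega_{11}x+\omega_{12}t)$$
is injective with image $L$. The next lemma is the linear version of the persistence of generating functions in symplectic
geometry (see \cite{Si}, \cite{La}, \cite{BL}). We include a proof that covers both signs.

\begin{lemma}\label{generating}
Let $u$ be an isometry of $H(F)$ homotopic to the identity. Then $u(F)$ is generated by a form on $F\oplus T$, where $T$ is a sum
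of copies of $F\oplus F^\vee$.
\end{lemma}

\begin{proof}
The isometry $u$ is a product of isometries close to the identity. By Gaussian elimination, each of these is a product of
isometries of the three types
$$(x,y)\mapsto(x,y+\alpha x),\qquad (x,y)\mapsto(gx,(g^\vee)^{-1}y),\qquad (x,y)\mapsto(x+\beta y,y),$$
where $\alpha$ is a form on $F$ and $\beta$ is a form on $F^\vee$. The Lagrangian $F$ is generated by the zero form, with $T=0$.

Suppose that $\omega$ generates $L$. To generate the image of $L$ under the first type, add $\alpha$ to $\omega_{11}$. For the
second type, pull $\omega$ back by $g^{-1}\oplus1$. For the third, use the form on $F\oplus(F\oplus F^\vee\oplus T)$ given by
$$(x,x_1,y_1,t)\mapsto\big(y_1,\ \ \omega_{11}x_1+\omega_{12}t-y_1,\ \ -\eps(x-x_1-\beta y_1),\ \ \omega_{21}x_1+\omega_{22}t\big).$$
The last three components vanish exactly when $\omega_{21}x_1+\omega_{22}t=0$, the pair $(x_1,y_1)$ is the corresponding point of
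$L$, and $x=x_1+\beta y_1$. So this form generates the image of $L$.
\end{proof}

The auxiliary bundle $T$ has no negativity, so we must remove it before applying Proposition \ref{hprinciple}.

\begin{lemma}\label{complement}
Let $F=P\oplus Z$ with $\rk Z\ge\rk P+\dim Y+1$. Let $L'$ be a Lagrangian of $H(P)$, and put $L=L'\oplus Z\subset H(F)$. If
$[H(F);F^\vee,L]=0$, there is a continuous form $\omega$ on $F$ with $\Gamma_\omega\cap L=0$ in every fibre.
\end{lemma}

\begin{proof}
By (L), the Lagrangians $F^\vee$ and $L$ are homotopic. So $L=u(F^\vee)$ for an isometry $u$ homotopic to the identity, and $u(F)$
is complementary to $L$. Let $\omega$ be a form on $F\oplus T$ generating $u(F)$, as in Lemma \ref{generating}. Then
\begin{equation}\label{transverse}
\Gamma_\omega\cap(L'\oplus Z\oplus T)=0\quad\text{in }H(P\oplus Z\oplus T).
\end{equation}
In particular $\omega$ is injective on $Z\oplus T$. Its restriction $\omega'$ to a form on $Z\oplus T$ therefore has, at each
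point, rank
$$q\ \ge\ \rk Z+\rk T-\rk P\ \ge\ \rk T+\dim Y+1.$$

The bundle $T$ carries a non-degenerate form $\omega_0$. Consider the open subset of $\Hom(T,Z\oplus T)$ consisting of those $j$
for which all eigenvalues of $R_j=\omega_0^{-1}j^\vee\omega'j$ have positive real part. The homotopy $jR_j^{-t/2}$, $0\le t\le1$,
retracts each fibre onto the space of $j$ with $j^\vee\omega'j=\omega_0$. That space is the product of a vector space with
$O_q(\CC)/O_{q-\rk T}(\CC)$ or $Sp_q(\CC)/Sp_{q-\rk T}(\CC)$, so it is $(\dim Y)$-connected. By (M), there is an embedding
$j:T\to Z\oplus T$ over $Y$ with $j^\vee\omega'j$ non-degenerate.

Since $\rk Z>\dim Y$, this embedding is homotopic to the standard one. Hence it extends to an automorphism $g$ of $Z\oplus T$.
Pull $\omega$ back by $1_P\oplus g$. Then (\ref{transverse}) still holds, and now the block $\omega_{22}$ on $T$ is invertible.
The form $\omega_{11}-\omega_{12}\omega_{22}^{-1}\omega_{21}$ on $F$ has the required property.
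\end{proof}

We return to the family $V^+$ over $S=S^k$.

\begin{proposition}\label{lagrangian}
Let $(P,A)$ be as in Proposition \ref{presentation}. Let $d\ge k+2$, and let $F=\sO(-d)^a\to P$ be a constant surjection whose
kernel $Z$ has rank at least $\rk P+k+2n+1$. Then there is a holomorphic family of Lagrangians $M\subset V^+$ such that
\begin{enumerate}
\item $M$ is homotopic, through smooth families of Lagrangians of $\xi^+$, to a constant one;
\item there are exact sequences of holomorphic families
$$0\to M\to F\to A_F^\vee\to0,\qquad 0\to A^\vee\to A_F^\vee\to Z^\vee\to0.$$
\end{enumerate}
\end{proposition}

\begin{proof}
Since $Z$ is constant, $c(F,A_F)=0$. By (\ref{change}) and (L), there is a smooth Lagrangian $\mu$ of $\xi^+$ with
$c(F,A_F,\mu)=0$. Lemma \ref{complement} then gives a continuous form $\omega$ on $F$, over $S\times X$, with
$\Gamma_\omega\cap\tilde\mu=0$.

Let $E$ be the bundle of forms on $F$. It is a sum of copies of $\sO(2d)$. Let $\Sigma\subset E$ be the closed set of forms whose
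graph meets $A_F$ in a non-zero vector. It is algebraic in each slice, and $\omega$ avoids it because $A_F\subset\tilde\mu$.

We bound the codimension of $\Sigma$ in a fibre. The lines in $A_F$ form a projective space of dimension $a-m-1$. A vector
$(x,y)\ne0$ can lie in a graph only if $x\ne0$. The forms sending $x$ to $y$, if there are any, make up an affine subspace of
codimension $a-1$ for skew forms ($\eps=1$), and of codimension $a$ for symmetric forms ($\eps=-1$). So $\Sigma$ has codimension at
least $m$ in the first case and $m+1$ in the second. By (\ref{bound}), this is at least $n+2$.

Proposition \ref{hprinciple} gives a homotopy $\omega_t$, avoiding $\Sigma$, from $\omega$ to a holomorphic family of forms
$\omega_1$. The pairing of $H(F)$ defines a map $F\cong\Gamma_{\omega_t}\to A_F^\vee$. It is surjective, because the kernel of its
transpose is $\Gamma_{\omega_t}\cap A_F=0$. Its kernel $M_t=\Gamma_{\omega_t}\cap A_F^\perp$ has rank $m$, and embeds in
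$A_F^\perp/A_F=V^+$ as a Lagrangian. The family $M=M_1$ is holomorphic and satisfies (2).

Finally, $M_0$ is complementary to $\mu$. The Lagrangian complements of $\mu$ form a bundle of affine spaces, so $M_0$ is
homotopic to a constant one. This proves (1).
\end{proof}

\section{Holomorphic structures on a bundle}

We first show that a family of vector bundles of the kind just constructed can be contracted.

\begin{proposition}\label{kernel}
Let $\lambda$ be a smooth vector bundle of rank at least $n+1$ on $X$, and let $M$ be the holomorphic family given by a map
$S^k\to\sC(\lambda)$. Suppose that there is an exact sequence of holomorphic families
$$0\to M\to F\to B\to0,\qquad F=\sO(-d)^a.$$
Suppose also that $B$ is concordant, through $\rho$-regular bundles, to a constant bundle $D$ having $J$ as a direct summand, and
that $d\ge\rho+k+3$. Then the map $S^k\to\sC(\lambda)$ is null-homotopic.
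\end{proposition}

\begin{proof}
Let $\Delta$ be the disc with boundary $S^k$. We have $\rk B\ge\rk J\ge n+k+1$. The space of linear injections
$\CC^{\rk\lambda}\to\CC^a$ is $(2\rk B)$-connected. So the embeddings $i_s:\lambda=M_s\to F$ extend to a smooth family of
embeddings over $\Delta$. Trivializing the quotient along $\Delta$, we get a smooth bundle $\beta$ on $X$ and exact sequences
$$0\to\lambda\xrightarrow{i_s}F\xrightarrow{q_s}\beta\to0,\qquad s\in\Delta.$$
On the boundary, $B$ defines a map $\varphi:S^k\to\sC(\beta)$ for which the $q_s$ are holomorphic.

We claim that $\varphi$ is null-homotopic within the $\rho$-regular structures. Trivialize the given concordance smoothly along
$[0,1]$, and identify $\beta$ with the smooth bundle underlying $D$. This deforms $\varphi$ into a map
$s\mapsto g_s\bar\partial_Dg_s^{-1}$, where $g$ is a family of smooth automorphisms of $D$. Since $2\rk D\ge2n+k+2$, the homotopy
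class of $g$ is determined by its class in
$$KU^{-1}(S^k\times X)=\bigoplus_{j=0}^nKU^{-1}(S^k)\cdot[\sO(j)].$$
Every element of $KU^{-1}(S^k)$ is represented by a map $S^k\to GL_{k+1}(\CC)$. Hence $g$ is homotopic to a family of holomorphic
automorphisms of $J$, extended by the identity to $D$. These fix $\bar\partial_D$, which proves the claim.

Extend $\varphi$ to $\Delta$ in this way, and write $B$ for the extended family. Apply Proposition \ref{hprinciple} to the pair
$(\Delta,S^k)$, the family $\Hom(F,B)=B(d)^a$ and the section $q$, with $l=d-\rho$. Take for $\Sigma$ the non-surjective maps,
which have codimension $\rk\lambda+1\ge n+2$. We obtain a homotopy of surjections, fixed over $S^k$, from $q$ to a holomorphic
family of surjections.

The kernels form a bundle on $\Delta\times[0,1]\times X$. By means of $i$, it is identified with $\lambda$ over
$\Delta\times\{0\}\cup S^k\times[0,1]$, and this identification extends to $\Delta\times[0,1]$. Over $\Delta\times\{1\}$ the
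kernels are holomorphic. They give the required extension $\Delta\to\sC(\lambda)$.
\end{proof}

\begin{theorem}\label{uniqueness}\textup{(\textbf{Uniqueness})}
Let $\xi$ be a smooth orthogonal bundle of rank at least $2n+3$, or a smooth symplectic bundle of rank at least $2n+2$, on
$\PP^n$. For every $k\ge0$, every continuous map $S^k\to\sC(\xi)$ is null-homotopic.
\end{theorem}

\begin{proof}
Let $V$ be the corresponding family. Choose a presentation $(P,A)$ of $V^+$ as in Proposition \ref{presentation}, and a
concordance from $A^\vee$ to a constant bundle $D_0$ having $J$ as a summand. Choose $\rho\ge0$ such that $P^\vee$ and all members
of this concordance are $\rho$-regular. Next choose $d\ge\rho+k+3$ such that $P(d)$ is globally generated. Finally choose a
surjection $F=\sO(-d)^a\to P$ with $a$ large enough for Proposition \ref{lagrangian}, and let $M\subset V^+$ be the resulting
Lagrangian. The sequence
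$$0\to P^\vee\to\sO(d)^a\to Z^\vee\to0$$
shows that $Z^\vee$ is $\rho$-regular, whatever the values of $d$ and $a$.

If $e=1$, a Lagrangian of $\xi\oplus\sO$ is not contained in $\xi$ at any point, so it maps onto $\sO$. Thus for either value of
$e$, the intersection $M'=M\cap V$ is a holomorphic family of isotropic subbundles of rank $m-e$, with $M/M'\cong\sO^e$. It is
homotopic through isotropic subbundles to a constant one, $\lambda\subset\xi$. Cover this homotopy by a homotopy of isometries of
$\xi$ starting at the identity. Acting with these isometries, we may assume that $M'=\lambda$.

Split $\xi=\lambda\oplus\nu\oplus\lambda^\vee$ smoothly, with $\lambda^\vee$ isotropic and $\nu$ the orthogonal complement of
$\lambda\oplus\lambda^\vee$. The operators $\bar\partial_s$ preserve $\lambda$ and $\lambda^\perp$, so they are upper triangular.
Conjugation by the isometry $\operatorname{diag}(t,1,t^{-1})$ multiplies the off-diagonal blocks by $t$ or $t^2$. Letting $t$ tend
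to zero, we deform the operators to their diagonal parts. The bundle $\nu$ has rank at most one, so it has only one
$\bar\partial$-operator compatible with its form. Our map is therefore homotopic to a composite
$$S^k\to\sC(\lambda)\to\sC(\xi),$$
in which the first map is given by $M'$.

The quotient $B=F/M'$ has a filtration with factors $\sO^e$, $A^\vee$ and $Z^\vee$. So it is concordant, through $\rho$-regular
bundles, to the constant bundle $\sO^e\oplus D_0\oplus Z^\vee$. Since $\rk\lambda=m-e\ge n+1$, Proposition \ref{kernel} shows that
the first map is null-homotopic.
\end{proof}

It remains to see that there is at least one holomorphic structure.

\begin{theorem}\label{existence}\textup{(\textbf{Existence})}
Under the hypotheses of Theorem \ref{uniqueness}, the space $\sC(\xi)$ is not empty.
\end{theorem}

\begin{proof}
Intersecting a smooth Lagrangian of $\xi^+$ with $\xi$, we get $\xi\cong H(\lambda)\oplus\sO^e$, where $\rk\lambda\ge n+1$. Write
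$[\lambda]=[P]-[C]$ in $KU^0(X)$, with $P$ and $C$ sums of line bundles. Choose $d\ge0$ such that $P(d)$ and $C(d)$ are globally
generated, and a surjection $F=\sO(-d)^a\to P$ with kernel $Z$.

The bundle $\Hom(F,C\oplus Z^\vee)$ is globally generated, and the non-surjective maps have codimension $\rk\lambda+1>n$ in each
fibre. So a general holomorphic map $F\to C\oplus Z^\vee$ is surjective. Its kernel $M$ has class $[\lambda]+[Z]-[Z^\vee]$. Since
$H(Z)\cong H(Z^\vee)$, the holomorphic $\eps$-bundle $H(M)\oplus\sO^e$ is stably isometric to $\xi$ as a smooth bundle. Both have
rank $N>2n=\dim_{\mathbb R}X$, so they are isometric.
\end{proof}

Let $G$ be $O_N(\CC)$ or $Sp_N(\CC)$, and let $\sG(\xi)$ be the group of smooth isometries of $\xi$. As in \cite[\S2]{AB}, the
space $B\sG(\xi)$ has the weak homotopy type of the component $\Map_\xi(X,BG)$ of maps classifying $\xi$. We obtain the following.

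\begin{corollary}\label{moduli}
Let $N\ge2n+3$ in the orthogonal case and $N\ge2n+2$ in the symplectic case.
\begin{enumerate}
\item The homotopy quotient of $\sC(\xi)$ by $\sG(\xi)$ is weakly equivalent to $\Map_\xi(\PP^n,BG)$.
\item For every compact polyhedron $S$, every topological $G$-bundle on $S\times\PP^n$ underlies a holomorphic family of
$G$-bundles, which is unique up to concordance.
\end{enumerate}
\end{corollary}

\begin{proof}
The homotopy quotient is a bundle over $B\sG(\xi)$ with fibre $\sC(\xi)$, which gives (1). The holomorphic structures on a smooth
family are the sections of a bundle over $S$ with fibres of the form $\sC(\xi)$, which gives (2).
\end{proof}

Holomorphic structures lift uniquely along finite coverings. So the main theorem also holds for principal bundles with group
$SO_N(\CC)$ or $Spin_N(\CC)$, for $N\ge2n+3$.

\section{Examples}

\begin{example}
Let $V=H(\sO^m)$ be trivial, with the presentation $P=\sO^m$, $A=0$. For $F=\sO(-d)^a$, the Lagrangian of Proposition
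\ref{lagrangian} is the kernel of a map $F\to Z^\vee$. Its dual has total Chern class
$$\left(\frac{1+d\mathsf h}{1-d\mathsf h}\right)^a,$$
where $\mathsf h$ is the hyperplane class. Thus the topological type of the Lagrangian changes with $d$ and $a$. This is why the
smooth Lagrangian $\mu$ is chosen after $F$, and why $c(P,A)$ is taken modulo constant classes.

Applied to a single bundle, the construction shows that every holomorphic orthogonal or symplectic bundle in our range has a
holomorphic isotropic subbundle of rank $\lfloor N/2\rfloor$. Some bound on the rank is needed for this. A null correlation bundle
on $\PP^3$ is symplectic with $c_2=1$, whereas a line subbundle $\sO(j)$ would give $c_2=-j^2$.
\end{example}

\begin{example}
Topological symplectic bundles of a given rank on $\PP^3$ are classified by $c_2\in\ZZ$ and by the Atiyah--Rees invariant
$\alpha\in\ZZ/2$ (see \cite{AR}). For a holomorphic bundle,
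$$\alpha(V)=h^0(V(-2))+h^1(V(-2))\pmod 2.$$
By Corollary \ref{moduli}, in each even rank $N\ge8$ all pairs $(c_2,\alpha)$ occur. Moreover, two holomorphic symplectic bundles
with the same pair are joined by a path of such bundles.

For $n\not\equiv1\pmod4$, the group $KO^0(\PP^n)$ has no torsion \cite{Fu}. In these dimensions, two holomorphic orthogonal bundles
of the same rank $N\ge2n+3$ are joined by a path of such bundles exactly when they have the same Chern classes.
\end{example}

\begin{example}
Let $G$ be $Sp_{2l}(\CC)$ or $SO_{2l+1}(\CC)$, with $l\ge n+1$. Rationally, $BG$ is a product of Eilenberg--MacLane spaces in
degrees $4,8,\dots,4l$. Thom's description of mapping spaces, used as in \cite[\S2]{AB}, now computes the rational
$\sG(\xi)$-equivariant cohomology of $\sC(\xi)$. It is the polynomial ring on the K\"unneth components of positive degree of the
classes $c_2,c_4,\dots,c_{2l}$ of the universal bundle. Its Poincar\'e series is
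$$\prod_{i=1}^{l}\ \prod_{j=0}^{\min(n,\,2i-1)}\frac1{1-t^{4i-2j}},$$
for every topological type $\xi$.
\end{example}

\end{document}
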